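\documentclass[11pt,a4paper]{article}
\usepackage[text={160mm,254mm},centering]{geometry}
\usepackage{parskip,hyperref,amsthm,amsmath,amssymb,microtype}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remarks}

\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\Ql}{\mathbf{Q}_{\ell}}
\newcommand{\Fl}{\mathbf{F}_{\ell}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pH}{{}^{p}\mathcal{H}}
\newcommand{\Pt}{\Psi^{\mathrm{tame}}}
\DeclareMathOperator{\DR}{DR}

\title{Sharp bounds for Betti numbers of affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let \(V\subset\A^{N}\) be the zero locus of any set of polynomials of
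degree at most \(d\).  In every characteristic, we prove that the
\(i\)th Betti number of \(V\) is at most that of a general
\(i\)-dimensional complete intersection of degree \(d\) hypersurfaces.
The total Betti number is therefore at most \(((2d-1)^{N}+1)/2\).  In
characteristic zero we bound it by
\(\binom{N-1}{\lfloor (N-1)/2\rfloor}d^{N}\), and this coefficient is
optimal.  This settles the characteristic zero case of a question of
Wan and Zhang.
\end{abstract}

\section{Introduction}

Fix an algebraically closed field \(k\), a prime
\(\ell\neq\operatorname{char}k\), and positive integers \(N,r,d\).
Throughout, \(V\subset\A^{N}_{k}\) is the common zero locus of
polynomials \(f_{1},\ldots,f_{r}\) of degree at most \(d\).  Its
dimension and singularities are arbitrary.  Put
\[
b_{i}(V)=\dim\HH^{i}(V;\Ql),\qquad
B(V)=\sum_{i}b_{i}(V),\qquad
B_{c}(V)=\sum_{i}\dim\HH^{i}_{c}(V;\Ql).
\]
By Artin vanishing, \(b_{i}(V)=0\) for \(i\geqslant N\).

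Over \(\CC\), Milnor \cite{m} showed that
\(B(V)\leqslant d(2d-1)^{2N-1}\).  Katz \cite{k2} asked for an explicit
bound valid over every field.  Zhang \cite{z} found one, of the correct
order \(d^{N}\):
\begin{equation}\label{eq:z}\tag{Z}
B(V)\leqslant 2r^{r}(rd+3)^{N},\qquad
B(V)\leqslant 2(N+1)^{2N+1}(d+1)^{N}.
\end{equation}
For compact supports, Wan and Zhang \cite{wz} then proved
\begin{equation}\label{eq:wz}\tag{WZ}
B_{c}(V)\leqslant 3^{r}\binom{N+r-1}{r-1}(2d+1)^{N},\qquad
B_{c}(V)<3(24d+12)^{N}.
\end{equation}
When \(\dim V=N-r\) they obtained
\(B_{c}(V)\leqslant\binom{N-1}{r-1}(d+1)^{N}\), whose leading term is
optimal.  Pan, Zhang and Zhang \cite{pzz} found the optimal leading
term for hypersurfaces in a projective local complete intersection.
For arbitrary \(V\), the following was left open in \cite[\S1.2]{wz}.

\begin{question}[Wan--Zhang]
Let \(s=\min\{r-1,\lfloor (N-1)/2\rfloor\}\).  With \(N\) and \(r\)
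fixed, is the largest value of \(B_{c}(V)\) asymptotic to
\(\binom{N-1}{s}d^{N}\) as \(d\to\infty\)?
\end{question}

Our first result gives the exact maximum of each Betti number.  For
\(0\leqslant i\leqslant N-1\), set
\[
\beta_{i}(N,d)=\sum_{a=i+1}^{N}\binom{N}{a}\binom{a-1}{i}(d-1)^{a}.
\]

\begin{theorem}\label{thm:each}
In any characteristic, \(b_{0}(V)\leqslant 1+\beta_{0}(N,d)=d^{N}\) and
\[
b_{i}(V)\leqslant\beta_{i}(N,d)\qquad(1\leqslant i\leqslant N-1).
\]
The bound in degree \(i\) is attained by the intersection of \(N-i\)
general hypersurfaces of degree \(d\).
\end{theorem}

Since \(\sum_{i}\binom{a-1}{i}=2^{a-1}\), adding these inequalities
gives the next theorem.

\begin{theorem}\label{thm:total}
In any characteristic,
\[
B(V)\leqslant\frac{(2d-1)^{N}+1}{2}.
\]
\end{theorem}

The maxima in Theorem~\ref{thm:each} are attained by different
varieties.  In characteristic zero, we show that all the Betti numbers
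of one variety obey a single inequality of B\'ezout type.

\begin{theorem}\label{thm:zero}
If \(\operatorname{char}k=0\), then
\[
\sum_{i=0}^{N-1}\frac{b_{i}(V)}{\binom{N-1}{i}}\leqslant d^{N}.
\]
Moreover, with \(s=\min\{r-1,\lfloor (N-1)/2\rfloor\}\),
\[
\max\{B(V),B_{c}(V)\}\leqslant\binom{N-1}{s}d^{N}.
\]
\end{theorem}

\begin{remark}
(i) A general intersection of \(s+1\) hypersurfaces of degree \(d\) has
\(B=B_{c}\geqslant\beta_{N-1-s}(N,d)\geqslant\binom{N-1}{s}(d-1)^{N}\).
So in characteristic zero the question has a positive answer, for \(B\)
as well as for \(B_{c}\).  In particular, the supremum \(B(N,d)\) of
\(B(V)\) over all \(r\) and \(V\) then satisfies
\[
\binom{N-1}{\lfloor (N-1)/2\rfloor}(d-1)^{N}\leqslant B(N,d)\leqslant
\binom{N-1}{\lfloor (N-1)/2\rfloor}d^{N}.
\]

(ii) For fixed \(N,r,d,\ell\), Theorem~\ref{thm:zero} holds in all but
finitely many characteristics.  Indeed, generic base change
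\cite[1.9]{d} and noetherian induction partition the space of tuples
\((f_{1},\ldots,f_{r})\) over \(\mathbf{Z}[1/\ell]\) into finitely many
strata on which both kinds of Betti numbers are constant.  A stratum
with no point of characteristic zero lies over finitely many primes.

(iii) We have not proved Theorem~\ref{thm:zero} in every positive
characteristic.  There, the coefficient \(2^{N-1}\) of \(d^{N}\) in
Theorem~\ref{thm:total} exceeds the lower bound in (i) by a factor of
at most \(\sqrt{2N}\).  The corresponding coefficient in \eqref{eq:z}
is \(2(N+1)^{2N+1}\).

(iv) The middle compactly supported Betti number of a complete
intersection is compared with that of a general one in \cite{wz}; see
also \cite{st} for general fibers of complex polynomials.
Theorem~\ref{thm:each} needs no such hypothesis and covers every
degree.  The first inequality of Theorem~\ref{thm:zero} has the shape
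of the LYM inequality for antichains.  Bj\"orner and Kalai \cite{bk}
related antichains to Betti numbers of simplicial complexes, but we do
not use their results.
\end{remark}

For local complete intersections we get the optimal coefficient in
every characteristic, however many equations are needed globally.

\begin{theorem}\label{thm:lci}
Let \(k\) have any characteristic.  Suppose that
\(\dim V\leqslant N-c\) with \(c\geqslant1\), and that \(V\) is locally
the zero set of \(e\) regular functions, of any degrees.  Then
\[
\max\{B(V),B_{c}(V)\}\leqslant d^{N}\sum_{j=c}^{e}\binom{N-1}{j-1}.
\]
In particular, for a set-theoretic local complete intersection of pure
codimension \(c\), both numbers are at most \(\binom{N-1}{c-1}d^{N}\).
\end{theorem}

For \(V\neq\A^{N}\) one can always take \(c=1\) and \(e=r\).  This
improves each of the bounds in \eqref{eq:z} and \eqref{eq:wz}, and
gives \(B_{c}(V)\leqslant2^{N-1}d^{N}\).

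\section{The proofs}

The theorems are trivial for \(V=\A^{N}\), so we assume that all the
\(f_{a}\) are nonzero.  The coefficient field \(\Lambda\) is \(\Fl\) or
\(\Ql\).  We write \(\DD\) for Verdier duality and ignore Tate twists.
We use Artin's theorem in the form \cite[4.1.1, 4.1.2]{bbd}: for an
affine morphism \(\pi\), the functor \(R\pi_{*}\) preserves
\({}^{p}D^{\leqslant0}\) and \(R\pi_{!}\) preserves
\({}^{p}D^{\geqslant0}\).

\subsubsection*{General hyperplanes and general complete intersections}

Let \(Z\to\PP^{M}\) be a morphism of varieties.  The universal
hyperplane section of \(Z\) is smooth over \(Z\).  Smooth base change,
followed by generic base change over the space of hyperplanes
\cite[1.9, 2.9]{d}, gives the following standard facts.  Here \(Z_{A}\)
is the preimage of a hyperplane \(A\).
\begin{itemize}
\item[(G1)] If \(u\colon Z^{\circ}\to Z\) is an open immersion and
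\(K\in D^{b}_{c}(Z^{\circ})\), then the formation of \(Ru_{*}K\)
commutes with restriction to \(Z_{A}\) for general \(A\).
\item[(G2)] If \(K\in D^{b}_{c}(Z)\), then
\((\DD K)|_{Z_{A}}\simeq\DD(K|_{Z_{A}})[2]\) for general \(A\).
\end{itemize}

\begin{theorem*}[Deligne {\cite[Corollary~A.5]{k1}}]
If \(\mathcal{P}\) is a perverse sheaf on \(\A^{M}\) and \(A\) is a
general affine hyperplane, then \(\HH^{q}(\A^{M},A;\mathcal{P})=0\) for
\(q\neq0\).  In particular, restriction to \(A\) is injective on
\(\HH^{q}(\A^{M};\mathcal{P})\) for \(q<0\).
\end{theorem*}

We recall the argument, since we also need finite coefficients.  For
\(q>0\), apply Artin's theorem to the extension by zero of
\(\mathcal{P}|_{\A^{M}\setminus A}\).  For \(q<0\), let
\(u\colon\A^{M}\to\PP^{M}\) be the inclusion.  By (G1) the group is
\(\HH^{q}_{c}(\PP^{M}\setminus\overline{A};Ru_{*}\mathcal{P})\), which
vanishes by Artin's theorem.

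Call the zero scheme \(Z\subset\A^{N}\) of \(j\) polynomials of degree
\(\leqslant d\) a \emph{transversal complete intersection} if their
degree \(d\) homogenizations define a smooth scheme
\(\overline{Z}\subset\PP^{N}\) of codimension \(j\), transversal to the
hyperplane at infinity.  This is an open condition on the polynomials,
and general polynomials satisfy it by Bertini's theorem.  The following
computation is classical.

\begin{lemma}\label{lem:ci}
The reduced cohomology of a transversal complete intersection of
dimension \(i\), \(0\leqslant i\leqslant N-1\), is concentrated in
degree \(i\) and has dimension \(\beta_{i}(N,d)\).  For \(i\geqslant1\),
\begin{equation}\label{eq:rec}
\beta_{i}(N,d)+\beta_{i-1}(N-1,d)=\binom{N-1}{i}d^{N-i}(d-1)^{i}.
\end{equation}
\end{lemma}

\begin{proof}
For \(a\geqslant1\), the coefficient of \((d-1)^{a}\) on the left of
\eqref{eq:rec} is
\[
\tbinom{N}{a}\tbinom{a-1}{i}+\tbinom{N-1}{a}\tbinom{a-1}{i-1}
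=\tbinom{N-1}{a-1}\tbinom{a-1}{i}+\tbinom{N-1}{a}\tbinom{a}{i}
=\tbinom{N-1}{i}\tbinom{N-i}{a-i}.
\]
This proves \eqref{eq:rec}.

Let \(Z\) be as in the statement and put \(j=N-i\).  Compare the Gysin
sequences of \(\A^{N}\subset\PP^{N}\) and \(Z\subset\overline{Z}\).  The
weak Lefschetz theorem and the five lemma give
\(\HH^{q}(\A^{N})\simeq\HH^{q}(Z)\) for \(q<i\), and \(\HH^{q}(Z)=0\)
for \(q>i\) because \(Z\) is affine.  The Chern class formulas for
\(\overline{Z}\) and \(\overline{Z}\setminus Z\) show that \(\chi(Z)\)
is the coefficient of \(h^{i}\) in
\[
\frac{d^{j}(1+h)^{N}}{(1+dh)^{j}}
=d^{j}\sum_{a\geqslant0}\binom{a+j-1}{a}(1-d)^{a}h^{a}(1+h)^{i-a}.
\]
Hence \(\chi(Z)=d^{j}\sum_{a=0}^{i}\binom{a+j-1}{a}(1-d)^{a}\).  For
fixed \(j\), the numbers \((-1)^{i}(\chi(Z)-1)\) therefore satisfy the
recursion \eqref{eq:rec}.  For \(i=0\) the value is
\(d^{j}-1=\beta_{0}(j,d)\), and the lemma follows.
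\end{proof}

\subsubsection*{Upper bounds for individual Betti numbers}

In this part \(\Lambda=\Fl\).  For a morphism \(\pi\colon Y\to\A^{1}\),
let \(Y_{0}\) be the fiber over \(0\) and \(Y_{\bar\eta}\) the geometric
generic fiber.  Let \(\Psi_{Y}\in D^{b}_{c}(Y_{0})\) be the nearby
cycles of the constant sheaf.  The invariants of wild inertia form a
direct summand of \(\Psi_{Y}\), namely
\begin{equation}\label{eq:tame}
\Pt_{Y}=\varinjlim_{m}\;\bigl(Ru_{*}\pi^{*}[m]_{*}\Lambda\bigr)\big|_{Y_{0}}.
\end{equation}
Here \(u\) is the inclusion of \(Y\setminus Y_{0}\), the integer \(m\)
is invertible in \(k\), and \([m]\) is the \(m\)th power map of
\(\mathbf{G}_{\mathrm{m}}\).  If \(Y_{\bar\eta}\) is smooth of pure
dimension \(i\), then \(\Psi_{Y}[i]\) is perverse and self-dual
\cite[4.2, 4.5]{i}.  In that case \(\Pt_{Y}[i]\) is perverse too.

The next lemma adapts the specialization lemma of Wan and Zhang
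\cite{wz} to nearby cycles.  Self-duality is what lets us pass from
compact supports to ordinary cohomology.

\begin{lemma}\label{lem:special}
If \(Y\) is affine and \(Y_{\bar\eta}\) is smooth of pure dimension
\(i\), then
\[
\dim\HH^{i}(Y_{0};\Psi_{Y})\leqslant\dim\HH^{i}(Y_{\bar\eta};\Lambda).
\]
\end{lemma}

\begin{proof}
By duality on both sides, it suffices to prove the inequality for
\(\HH^{i}_{c}\).  Let \((T,o)\to(\A^{1},0)\) be a nonconstant map from a
smooth connected pointed curve.  Write \(\pi_{T}\colon Y_{T}\to T\) for
the base change and \(u_{T}\) for the inclusion of
\(Y_{T}\setminus Y_{0}\).  After shrinking \(T\) around \(o\), the
variety \(Y_{T}\setminus Y_{0}\) is smooth of pure dimension \(i+1\).
By Artin's theorem,
\[
K=R\pi_{T!}Ru_{T*}\Lambda[i+1]\in{}^{p}D^{\geqslant0}(T).
\]
Thus \(\mathcal{H}^{q}K=0\) for \(q<-1\), and \(\mathcal{H}^{-1}K\) has
no nonzero section supported at \(o\).  Its stalk at \(o\) therefore
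injects into its geometric generic stalk:
\[
\HH^{i}_{c}\bigl(Y_{0};(Ru_{T*}\Lambda)|_{Y_{0}}\bigr)\hookrightarrow
\HH^{i}_{c}(Y_{\bar\eta};\Lambda).
\]
Every finite separable extension of the henselian local field of
\(\A^{1}\) at \(0\) arises from such a curve.  So
\(\HH^{i}_{c}(Y_{0};\Psi_{Y})\) is a filtered colimit of groups as on
the left, and it obeys the same dimension bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:each}]
We may enlarge \(k\) and assume that it is uncountable.  Fix
\(0\leqslant i\leqslant N-1\).  In the manner of Verdier's
specialization to the normal cone \cite{v}, consider
\[
Y^{N}=\{(x,z,t)\in\A^{N}\times\A^{r}\times\A^{1}:
f_{a}(x)=tz_{a}\text{ for }1\leqslant a\leqslant r\},
\]
mapped to \(\A^{1}\) by \(t\).  The fibers over \(t\neq0\) are copies of
\(\A^{N}\), and \(Y^{N}_{0}=V\times\A^{r}\).  The locus \(z=0\) is the
constant family \(V\times\A^{1}\), whose nearby cycles are the constant
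sheaf \cite[2.16]{d}.  Pulling back along \(Y^{N}_{0}\to V\) and
restricting to \(z=0\), we get maps
\[
\HH^{i}(V;\Lambda)\to\HH^{i}(Y^{N}_{0};\Lambda)\to
\HH^{i}(Y^{N}_{0};\Pt_{Y^{N}})\to
\HH^{i}(V;\Pt_{V\times\A^{1}})=\HH^{i}(V;\Lambda)
\]
whose composite is the identity.  Hence
\begin{equation}\label{eq:inj1}
\HH^{i}(V;\Lambda)\hookrightarrow\HH^{i}(Y^{N}_{0};\Pt_{Y^{N}}).
\end{equation}
The complex on the right is a shifted perverse sheaf, whatever the
singularities of \(V\).

Embed \(\A^{N}\times\A^{r}\) as a closed subvariety of some \(\A^{M}\),
using the \(z_{a}\) and the nonconstant monomials in \(x\) of degree
\(\leqslant d\).  Hyperplane sections then have equations
\(g(x)+\sum c_{a}z_{a}=0\) with \(\deg g\leqslant d\).  For
\(n=N,\ldots,i+1\), choose a very general hyperplane
\(A_{n}\subset\A^{M}\) and put
\[
Y^{n-1}=Y^{n}\cap(A_{n}\times\A^{1}).
\]
The fiber of \(Y^{n}\) over \(t\neq0\) is cut out in \(\A^{N}\) by
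\(N-n\) polynomials of the form \(g+t^{-1}\sum c_{a}f_{a}\).  At
\(t=1\) these are general polynomials of degree \(\leqslant d\).  By
openness, \(Y^{n}_{\bar\eta}\) is a transversal complete intersection
of dimension \(n\).  In particular \(\Pt_{Y^{n}}[n]\) is perverse.

Applying (G1) to each of the countably many terms of \eqref{eq:tame}
gives \(\Pt_{Y^{n}}|_{Y^{n-1}_{0}}\simeq\Pt_{Y^{n-1}}\).  Since
\(i-n<0\), Deligne's theorem yields
\begin{equation}\label{eq:inj2}
\HH^{i}(Y^{n}_{0};\Pt_{Y^{n}})\hookrightarrow
\HH^{i}(Y^{n-1}_{0};\Pt_{Y^{n-1}})\qquad(i<n\leqslant N).
\end{equation}
By universal coefficients, \eqref{eq:inj1}, \eqref{eq:inj2} and
Lemma~\ref{lem:special},
\[
b_{i}(V)\leqslant\dim\HH^{i}(V;\Fl)
\leqslant\dim\HH^{i}(Y^{i}_{0};\Psi_{Y^{i}})
\leqslant\dim\HH^{i}(Y^{i}_{\bar\eta};\Fl).
\]
Lemma~\ref{lem:ci} evaluates the last term and shows that the bound is
attained.
\end{proof}

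This also proves Theorem~\ref{thm:total}, and shows that both theorems
hold with \(\Fl\)-coefficients.

\subsubsection*{Upper bound for local complete intersections}

From now on \(\Lambda=\Ql\).  For a perverse sheaf \(\mathcal{P}\) on
\(\A^{N}\) and a general hyperplane \(A\), put
\[
\mu(\mathcal{P})=\dim\HH^{0}(\A^{N},A;\mathcal{P})
=\chi(\A^{N};\mathcal{P})-\chi(A;\mathcal{P}|_{A}).
\]
By Deligne's theorem, every \(K\in D^{b}_{c}(\A^{N})\) satisfies
\(\dim\HH^{q}(\A^{N},A;K)=\mu(\pH^{q}K)\) for general \(A\).  By (G2)
and Laumon's theorem \(\chi=\chi_{c}\) \cite{l}, we have
\(\mu(\DD\mathcal{P})=\mu(\mathcal{P})\).  Define
\[
\mu_{j}(V)=\mu(\pH^{N-j}\Lambda_{V})=\dim\HH^{N-j}(V,V\cap A;\Lambda).
\]
This number vanishes for \(j>N\) and for \(j<N-\dim V\), in particular
for \(j\leqslant0\).

Apply the long exact sequence of the pair \((\A^{N},A)\) to
\(\Lambda_{V}\) and to \(\DD\Lambda_{V}\), using (G2) in the second
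case.  We obtain
\[
b_{i}(V)\leqslant b_{i}(V\cap A)+\mu_{N-i}(V),\qquad
B_{c}(V)\leqslant B_{c}(V\cap A)+\sum_{j}\mu_{j}(V).
\]
Let \(V_{n}\subset\A^{n}\) be the result of cutting \(V\) by \(N-n\)
successive general hyperplanes.  As \(V_{0}=\varnothing\), iteration
gives
\begin{equation}\label{eq:cells}
b_{i}(V)\leqslant\sum_{j=1}^{N-i}\mu_{j}(V_{i+j}),\qquad
\max\{B(V),B_{c}(V)\}\leqslant\sum_{j=1}^{N}\sum_{i=0}^{N-j}\mu_{j}(V_{i+j}).
\end{equation}
We shall also use the elementary inequality
\begin{equation}\label{eq:geom}
\sum_{i=0}^{N-j}(d-1)^{i}\leqslant d^{N-j}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lci}]
We claim that
\begin{equation}\label{eq:mu-any}
\mu_{j}(V_{i+j})\leqslant\binom{i+j-1}{j-1}(d-1)^{i}d^{j}.
\end{equation}
For \(i=0\) this follows from \(b_{0}(V_{j})\leqslant d^{j}\).  For
\(i\geqslant1\), put \(n=i+j\) and use the exact sequence
\[
\HH^{i-1}(V_{n})\to\HH^{i-1}(V_{n-1})\to\HH^{i}(V_{n},V_{n-1})\to\HH^{i}(V_{n}).
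\]
By Theorem~\ref{thm:each}, the last term has dimension at most
\(\beta_{i}(n,d)\), and the cokernel of the first map has dimension at
most \(\beta_{i-1}(n-1,d)\).  (For \(i=1\), note that the image contains
the constants.)  Now \eqref{eq:rec} gives \eqref{eq:mu-any}.

Each \(V_{n}\) has codimension at least \(c\), so \(\mu_{j}(V_{n})=0\)
for \(j<c\).  Restriction to the zero set of one function takes
\({}^{p}D^{\geqslant q}\) into \({}^{p}D^{\geqslant q-1}\)
\cite[4.1.10]{bbd}.  Hence
\(\Lambda_{V_{n}}\in{}^{p}D^{\geqslant n-e}\), and \(\mu_{j}(V_{n})=0\)
for \(j>e\).  Insert \eqref{eq:mu-any} into \eqref{eq:cells}, bound
\(\binom{i+j-1}{j-1}\) by \(\binom{N-1}{j-1}\), and apply
\eqref{eq:geom}.
\end{proof}

\subsubsection*{Upper bounds in characteristic zero}

By the Lefschetz principle and the comparison theorem, we may take
\(k=\CC\) and use singular cohomology with complex coefficients.  We
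shall replace the factor \(d^{j}\) in \eqref{eq:mu-any} by an
intersection number \(v_{j}\).

Let \(F_{a}\in\CC[X_{0},\ldots,X_{N}]\) be the degree \(d\)
homogenization of \(f_{a}\).  Let \(X\subset\PP^{N}\times\PP^{r-1}\) be
the closure of the graph of \([F_{1}:\cdots:F_{r}]\).  It is the blow-up
of \(\PP^{N}\) along the ideal sheaf generated by the \(F_{a}\).  This
ideal defines an effective Cartier divisor \(E\) on \(X\), with
\(\OO_{X}(E)\simeq\OO_{X}(d,-1)\).  Writing \(h_{1},h_{2}\) for the
hyperplane classes of the two factors, set
\[
v_{j}=h_{1}^{N-j}h_{2}^{j-1}\cdot[E]
=h_{1}^{N-j}h_{2}^{j-1}(dh_{1}-h_{2})\cdot[X]\qquad(1\leqslant j\leqslant N).
\]
These are the degrees of the St\"uckrad--Vogel cycles of the system; see
\cite{g}.  They are nonnegative because \(E\) is effective, and they
vanish for \(j>r\).  A telescoping sum gives the refined B\'ezout
inequality
\begin{equation}\label{eq:bezout}
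\sum_{j=1}^{N}d^{N-j}v_{j}=\bigl((dh_{1})^{N}-h_{2}^{N}\bigr)\cdot[X]\leqslant d^{N}.
\end{equation}
If \(N\geqslant2\), the preimage in \(X\) of a general hyperplane of
\(\PP^{N}\) has no component inside \(E\).  Its cycle is therefore the
graph closure for the restricted polynomials.  Consequently the numbers
attached to \(V_{n}\) are again \(v_{1},\ldots,v_{n}\).

\begin{proposition}\label{prop:key}
For \(1\leqslant j\leqslant N\), we have
\(\displaystyle\mu_{j}(V)\leqslant\binom{N-1}{j-1}(d-1)^{N-j}v_{j}\).
\end{proposition}

The proof rests on two lemmas.  The first is the known formula for the
generic rank of a Fourier transform; compare \cite{br}.  Let
\(\partial_{1},\ldots,\partial_{N}\) be the partial derivatives on
\(\A^{N}\).  We use the algebraic Riemann--Hilbert correspondence
\cite[Chapters~6 and~7]{htt}, with \(\DR\) normalized to take regular
holonomic modules to perverse sheaves.  Regularity includes regularity
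at infinity.

\begin{lemma}\label{lem:rank}
If \(M\) is a regular holonomic algebraic \(\mathcal{D}\)-module on
\(\A^{N}\), then \(\mu(\DR M)\) is the rank of \(M\) over the domain
\(\CC[\partial_{1},\ldots,\partial_{N}]\).
\end{lemma}

\begin{proof}
We first check that, when \(N=1\),
\begin{equation}\label{eq:index}
\dim\operatorname{coker}(\partial_{1}-1\mid M)
-\dim\ker(\partial_{1}-1\mid M)=\mu(\DR M).
\end{equation}
Both sides are additive, and both equal \(1\) on a simple module
supported at a point.  After localizing, we may thus assume that \(M\)
is a regular connection of rank \(n\) on a dense open
\(T\subset\A^{1}\).  The right side is then \(n-n\chi(T)\).  The twist
of \(M\) by \(e^{-x}\) has irregularity \(n\) at infinity and \(0\)
elsewhere.  By the index formula \cite[II.6.21]{de}, its de Rham Euler
characteristic is \(n\chi(T)-n\).  This proves \eqref{eq:index}.

Now let \(N\) be arbitrary.  The Fourier transform of \(M\) is
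holonomic, so \(M\) is locally free of some finite rank \(\rho\) over a
dense open subset of \(\operatorname{Spec}\CC[\partial]\).  Choose
general linear coordinates, so that \((1,0,\ldots,0)\) lies in this
subset and \(A=\{x_{1}=a\}\) is a general hyperplane for general \(a\).
The Koszul complex of \(\partial_{1}-1,\partial_{2},\ldots,\partial_{N}\)
on \(M\), placed in degrees \(-N,\ldots,0\), has Euler characteristic
\(\rho\).  It is the cone of \(\partial_{1}-1\) on the direct image
\(G=(x_{1})_{+}M\).  The complex \(G\) has regular holonomic cohomology,
and \(\DR G=Rx_{1*}\DR M\).  By \eqref{eq:index} and generic base
change,
\[
\rho=\chi(\A^{1};\DR G)-\chi\bigl((\DR G)_{a}\bigr)
=\chi(\A^{N};\DR M)-\chi(A;\DR M|_{A})=\mu(\DR M).\qedhere
\]
\end{proof}

The second lemma is a two-parameter form of the weak algebraic Morse
inequalities; see \cite{dem,a}.

\begin{lemma}\label{lem:morse}
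Let \(\mathcal{F}\) be a coherent sheaf on \(\PP^{N}\times\PP^{r-1}\)
with support of dimension at most \(m\), and let \([\mathcal{F}]\) be
its \(m\)-cycle.  For \(0\leqslant q\leqslant m\) and all integers
\(a,b\geqslant0\),
\[
\dim\HH^{q}(\mathcal{F}(a,-b))\leqslant
\frac{a^{m-q}\,b^{q}}{(m-q)!\,q!}\;h_{1}^{m-q}h_{2}^{q}\cdot[\mathcal{F}]
+O_{\mathcal{F}}\bigl((1+a+b)^{m-1}\bigr).
\]
\end{lemma}

\begin{proof}
For \(m=0\) equality holds with no error term.  Let \(m>0\).  Since
\(\OO(1,0)\) is nef, asymptotic Riemann--Roch
\cite[1.4.40, 1.4.41]{laz} gives
\[
\dim\HH^{0}(\mathcal{F}(a,0))=\frac{a^{m}}{m!}\,h_{1}^{m}\cdot[\mathcal{F}]+O((1+a)^{m-1}),
\]
and \(\dim\HH^{q}(\mathcal{F}(a,0))=O((1+a)^{m-1})\) for \(q>0\).  A
general section of \(\OO(0,1)\) avoids the associated points of
\(\mathcal{F}\), and so gives an exact sequence
\[
0\to\mathcal{F}(0,-1)\to\mathcal{F}\to\mathcal{G}\to0.
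\]
Here \(\mathcal{G}\) has support of dimension at most \(m-1\), and
\([\mathcal{G}]=h_{2}\cdot[\mathcal{F}]\).  The inclusion
\(\mathcal{F}(a,-b)\subset\mathcal{F}(a,0)\) settles the case \(q=0\).
For \(q>0\), the long exact sequences give
\[
\dim\HH^{q}(\mathcal{F}(a,-b))\leqslant\dim\HH^{q}(\mathcal{F}(a,0))
+\sum_{c=0}^{b-1}\dim\HH^{q-1}(\mathcal{G}(a,-c)).
\]
We conclude by induction on \(m\), using
\(\sum_{c=0}^{b-1}c^{q-1}\leqslant b^{q}/q\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We count derivatives against pole orders, as in Bernstein's proof that
\(\CC[x,1/f]\) is holonomic \cite{be}.  The count takes place on the
blow-up.

\emph{Step 1: independent classes.}  The local cohomology module
\(M=\HH^{j}_{V}(\A^{N},\OO)\) is regular holonomic.  Since
\(\DR(R\Gamma_{V}\OO)=\DD(\CC_{V}[N])\), we have
\(\DR M=\DD(\pH^{N-j}\CC_{V})\).  By Lemma~\ref{lem:rank}, \(M\) has
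rank \(\mu_{j}(V)\) over \(\CC[\partial]\).  Put
\(U=\A^{N}\setminus V\).  The boundary map \(\HH^{j-1}(U,\OO)\to M\) is
surjective and commutes with the \(\partial_{\nu}\).  So
\(\HH^{j-1}(U,\OO)\) contains \(\mu_{j}(V)\) classes that are linearly
independent over \(\CC[\partial]\).  Let \(W\) be their \(\CC\)-span.

\emph{Step 2: pole orders.}  Let \(H\) be the pullback to \(X\) of the
divisor \(X_{0}=0\).  Then \(U=X\setminus(H\cup E)\), the inclusion
\(u\colon U\to X\) is affine, and \(u_{*}\OO_{U}\) is the union of its
subsheaves \(\OO_{X}(aH+bE)\).  We claim that
\begin{equation}\label{eq:poles}
\partial_{\nu}\,\OO_{X}(aH+bE)\subset\OO_{X}\bigl((a-1)H+(b+1)E\bigr)
\qquad(a,b\in\mathbf{Z}).
\end{equation}
To see this, fix indices \(\sigma\) and \(\tau\), and put
\(R=\CC[X_{0}/X_{\sigma},\ldots,X_{N}/X_{\sigma}]\),
\(g_{\alpha}=F_{\alpha}/X_{\sigma}^{d}\) and \(g=g_{\tau}\).  The rings
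\(S=R[g_{1}/g,\ldots,g_{r}/g]\) define affine charts covering \(X\).  On
such a chart, \(E\) has equation \(g\) and \(H\) has equation
\(y=X_{0}/X_{\sigma}\).  We have \(\partial_{\nu}=y\theta\) with
\(\theta=X_{\sigma}\,\partial/\partial X_{\nu}\).  The derivation
\(\theta\) preserves \(R\), and \(\theta(y)\in\{0,-y\}\) because
\(\nu\neq0\).  Moreover
\[
\theta(g_{\alpha}/g)=g^{-1}\bigl(\theta(g_{\alpha})-(g_{\alpha}/g)\theta(g)\bigr)\in g^{-1}S.
\]
Hence \(\theta(y^{-a}g^{-b}S)\subset y^{-a}g^{-b-1}S\), which proves
\eqref{eq:poles}.

\emph{Step 3: counting.}  Choose \(a\geqslant0\) such that \(W\) lies in
the image of \(\HH^{j-1}(X,\OO_{X}(aH+aE))\).  For \(n\geqslant0\), set
\[
\mathcal{L}_{n}=\OO_{X}\bigl((a-n)H+(a+n)E\bigr)
\simeq\OO_{X}\bigl(a(d+1)+n(d-1),\,-(a+n)\bigr),
\]
and let \(W_{n}\) be the image of \(\HH^{j-1}(X,\mathcal{L}_{n})\) in
\(\HH^{j-1}(U,\OO)\).  Then \(W\subset W_{0}\), and
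\(\partial_{\nu}W_{n}\subset W_{n+1}\) by \eqref{eq:poles}.  Applying
all monomials of degree \(\leqslant n\) in the \(\partial_{\nu}\) to
\(W\), we find
\begin{equation}\label{eq:lower}
\dim(W_{0}+\cdots+W_{n})\geqslant\mu_{j}(V)\binom{n+N}{N}.
\end{equation}
For an upper bound, let \(n\geqslant1\) and consider the exact sequence
\[
\HH^{j-1}(X,\mathcal{L}_{n}(-E))\to\HH^{j-1}(X,\mathcal{L}_{n})
\to\HH^{j-1}(E,\mathcal{L}_{n}|_{E}).
\]
Inside \(u_{*}\OO_{U}\) we have
\(\mathcal{L}_{n}(-E)=\mathcal{L}_{n-1}(-H)\subset\mathcal{L}_{n-1}\).
So the first term maps into \(W_{n-1}\).  Lemma~\ref{lem:morse}, with
\(\mathcal{F}=\OO_{E}\), \(m=N-1\) and \(q=j-1\), now gives
\[
\dim\frac{W_{n}+W_{n-1}}{W_{n-1}}
\leqslant\dim\HH^{j-1}(E,\mathcal{L}_{n}|_{E})
\leqslant\frac{(d-1)^{N-j}v_{j}}{(N-j)!\,(j-1)!}\,n^{N-1}+o(n^{N-1}).
\]
Since \(W_{0}\) is finite dimensional, summation yields
\[
\dim(W_{0}+\cdots+W_{n})\leqslant
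\binom{N-1}{j-1}(d-1)^{N-j}v_{j}\,\frac{n^{N}}{N!}+o(n^{N}).
\]
Compare this with \eqref{eq:lower} and let \(n\to\infty\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Proposition~\ref{prop:key}, applied to \(V_{i+j}\subset\A^{i+j}\), gives
\[
\mu_{j}(V_{i+j})\leqslant\binom{i+j-1}{i}(d-1)^{i}v_{j}.
\]
For \(i+j\leqslant N\), this binomial coefficient is at most
\(\binom{N-1}{i}\).  By \eqref{eq:cells}, \eqref{eq:geom} and
\eqref{eq:bezout},
\[
\sum_{i=0}^{N-1}\frac{b_{i}(V)}{\binom{N-1}{i}}
\leqslant\sum_{j=1}^{N}v_{j}\sum_{i=0}^{N-j}(d-1)^{i}
\leqslant\sum_{j=1}^{N}d^{N-j}v_{j}\leqslant d^{N}.
\]
The same binomial coefficient is also at most \(\binom{N-1}{j-1}\),
which is at most \(\binom{N-1}{s}\) for \(j\leqslant r\).  As
\(v_{j}=0\) for \(j>r\), the same three inequalities give
\[
\max\{B(V),B_{c}(V)\}\leqslant\binom{N-1}{s}\sum_{j=1}^{N}d^{N-j}v_{j}
\leqslant\binom{N-1}{s}d^{N}.\qedhere
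\]
\end{proof}

\end{document}
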